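\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Modulus of continuity for multifrequency cocycles]{The modulus of continuity of the Lyapunov exponents for multifrequency quasiperiodic cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

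\begin{abstract}
Consider analytic linear cocycles of any dimension over a Diophantine translation on $\T^d$, $d\ge2$. Near a cocycle with a gap in its Lyapunov spectrum, the corresponding sum of exponents is known to have modulus of continuity $\exp(-(\log 1/h)^\sigma)$ for some $\sigma>0$. We prove that for almost every translation any $\sigma<2/(d+1)$ is admissible. We also prove that H\"older continuity, which holds when $d=1$, fails for every $d\ge2$, already for Schr\"odinger cocycles with positive Lyapunov exponent. Among cocycles that need not be invertible, no $\sigma>3/(d+1)$ is admissible.
\end{abstract}

\maketitle

\section{Introduction and main statements}

A quasiperiodic cocycle is a map $(x,v)\mapsto(x+\om,A(x)v)$ of $\T^d\times\R^m$. Its Lyapunov exponents $L_1(A)\ge\dots\ge L_m(A)\ge-\infty$ are the exponential growth rates of the singular values of the iterates
$$A^{(n)}(x)=A(x+(n-1)\om)\cdots A(x+\om)A(x).$$
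The basic example comes from the Schr\"odinger operator
$$(H(x)\psi)_j=V(x+j\om)\psi_j-\psi_{j+1}-\psi_{j-1}\qquad\text{on }\ell^2(\Z).$$
We write $L(V)$ for the top exponent of the cocycle $\left(\begin{smallmatrix}V&-1\\1&0\end{smallmatrix}\right)$, so that $L(V-E)$ is the Lyapunov exponent at energy $E$.

For analytic $V$ and a strongly Diophantine frequency on the circle, M.~Goldstein and W.~Schlag \cite{GS} proved that this exponent, where positive, is H\"older continuous in $E$, and so is the integrated density of states. P.~Duarte and S.~Klein \cite{DK1} extended the result on the exponent to invertible cocycles of any dimension with a gap in the Lyapunov spectrum. Later work on the one-frequency case includes \cite{AJS,HS,YY}.

For $d\ge2$, both \cite{GS} and \cite{DK1} obtain only a modulus of the form
\begin{equation}\label{mod}
w_\sigma(h)=\exp\big(-(\log 1/h)^\sigma\big)
\end{equation}
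for some $\sigma>0$. This modulus is called log-H\"older in \cite{DK1} and weak-H\"older in later papers. Invertibility was removed in \cite{DK2,DK3}; see also \cite{Po}. The best explicit exponents that we know concern Schr\"odinger operators and almost every $\om$. They are $1/3$ for $d=2$ \cite{GS} and any $\sigma<1/d^3$ in general, due to W.~Liu \cite{Liu}. To our knowledge, it was not known whether the loss of H\"older continuity is real.

In this paper we improve the exponent and show that the loss is real. Throughout, $d\ge2$ and $\om$ satisfies
\begin{equation}\label{DC}
\dist(k\cdot\om,\Z)\ge\gamma|k|^{-\tau}\qquad\text{for all }k\in\Z^d\setminus\{0\},
\end{equation}
where $0<\gamma<1$ and $d\le\tau\le d+1$. Almost every $\om$ satisfies such a condition for every $\tau>d$. Let $C^\om_r(\T^d,\Mat(m,\R))$ be the space of real analytic cocycles that extend holomorphically to the strip $|\Im z|<r$ and continuously to its closure. Its norm $\norm{\cdot}_r$ is the supremum over the strip.

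\begin{theorem}\label{main1}
Let $A\in C^\om_r(\T^d,\Mat(m,\R))$ satisfy $L_k(A)>L_{k+1}(A)$, and let $0<\sigma<\frac2{\tau+1}$. Then for all $B_1,B_2$ in a neighborhood of $A$,
$$\big|(L_1+\dots+L_k)(B_1)-(L_1+\dots+L_k)(B_2)\big|\le w_\sigma(\norm{B_1-B_2}_r).$$
In particular, for almost every $\om$ this holds for every $\sigma<\frac2{d+1}$.
\end{theorem}

\begin{theorem}\label{main2}
Let $v\in C^\om_r(\T^d,\R)$ and $\ep>0$. For every sufficiently large $\la$ there are $V\in C^\om_r(\T^d,\R)$ with $\norm{V/\la-v}_r<\ep$ and $E_0\in\R$ such that $L(V-E)>0$ for all $E\in\R$, and
$$\limsup_{E\to E_0}\frac{|L(V-E)-L(V-E_0)|}{|E-E_0|^\alpha}=\infty\qquad\text{for every }\alpha>0.$$
The integrated density of states is not H\"older continuous at $E_0$ either.
\end{theorem}

Thus the one-frequency theorems of \cite{GS,DK1} are false in every dimension $d\ge2$, for every $\om$ satisfying \eqref{DC}. The next statement shows that the exponent in Theorem~\ref{main1} has the correct order in $d$.

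\begin{theorem}\label{main3}
Let $d\ge3$. There is $A\in C^\om_r(\T^d,\Mat(2,\R))$ with $L_1(A)=1$ and $L_2(A)=0$ such that for every $\sigma>\frac{\tau+3-d}{\tau+1}$ there are arbitrarily small $h>0$ with
$$L_1\left(A+\left(\begin{smallmatrix}0&h\\h&0\end{smallmatrix}\right)\right)-L_1(A)>w_\sigma(h).$$
For almost every $\om$, one such $A$ works for all $\sigma>\frac3{d+1}$.
\end{theorem}

For almost every $\om$ and $d\ge3$, the supremum of the exponents for which Theorem~\ref{main1} holds therefore lies in $[\frac2{d+1},\frac3{d+1}]$. We do not determine it exactly. The cocycle in Theorem~\ref{main3} is not invertible at every point.

The proof of Theorem~\ref{main1} follows the scheme of J.~Bourgain, M.~Goldstein and W.~Schlag \cite{BGS,B}, made quantitative in \cite{Liu}: one counts the resonances along an orbit and then applies Cartan's estimate. The new input is a sharp count, which closes a gap left in \cite{LPT}. Theorem~\ref{main3} adapts to ellipsoids the construction used in \cite{LPT} for hyperplanes.

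Theorem~\ref{main2} is proved by constructing eigenvalues that are arbitrarily flat as functions of the phase. Each additional resonance modifies one Taylor coefficient. This idea is modeled on the construction of homoclinic tangencies of high order by S.~Gonchenko, D.~Turaev and L.~Shilnikov \cite{GTS}. When $d\ge2$, the supply of resonances is unlimited.

Section~\ref{defs} fixes notations and lists the results we quote. Section~\ref{count} contains the counting theorem, and Section~\ref{ldt} derives a large deviation theorem from it. Section~\ref{ind}, which is independent of these two, constructs the flat eigenvalues. The main statements are proved in Section~\ref{proofs}. The last two sections contain consequences and remarks.

\section{Definitions and notations}\label{defs}

The letters $C,c$ denote positive constants that may change from line to line. For $x\in\T^d$, $|x|$ is the distance to $0$. A \emph{segment} of length $n$ is a sequence of $n$ consecutive points of an orbit of the translation.

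\subsection*{Orbits of the translation}
By \eqref{DC}, $|j\om|\ge\gamma|j|^{-\tau}$ for $j\ne0$. Approximation by Fej\'er means gives the standard bound
\begin{equation}\label{birk}
\Big|\frac1n\sum_{j=0}^{n-1}f(x+j\om)-\int f\Big|\le C\,\mathrm{Lip}(f)\,n^{-c}.
\end{equation}

\begin{lemma}\label{lattice}
Let $0<\rho\le1$.
\begin{enumerate}
\item[(a)] Every segment of length at least $C\rho^{-\tau}$ is $\rho$-dense in $\T^d$.
\item[(b)] A box in $\R\times\R^d$ with sides $\rho^{-\tau},\rho,\dots,\rho$ contains at most $C\rho^{d-\tau}$ points $(j,j\om-k)$ with $(j,k)\in\Z\times\Z^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
The lattice $\{(\rho^\tau j,\rho^{-1}(j\om-k))\}$ has covolume $\rho^{\tau-d}$. Its dual consists of the vectors $(\rho^{-\tau}(l-q\cdot\om),\rho q)$ with $(l,q)\in\Z\times\Z^d$. By \eqref{DC}, the nonzero ones have length at least $\gamma$. By Mahler's transference theorem \cite[Ch.~VIII]{Ca}, the lattice has a basis of vectors of length at most $C$. Both claims follow.
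\end{proof}

\subsection*{Quoted results}
Let $L^{(n)}(B)=\frac1n\int\log\norm{B^{(n)}}$. By subadditivity, $L^{(2n)}(B)\le L^{(n)}(B)$ and $L_1(B)=\inf_nL^{(n)}(B)$.

\smallskip
\noindent(Q1) \cite[Theorems 1.1 and 1.2]{DK3}. Each $L_k$ is continuous on the space $C^\om_r(\T^d,\Mat(m,\R))$. If $L_1(A)>L_2(A)$, there are $a,b\in(0,\frac12]$ such that for all $B$ near $A$ and all $n\ge n_0(A)$,
\begin{equation}\label{weak}
\big|\{x:\ |\tfrac1n\log\norm{B^{(n)}(x)}-L^{(n)}(B)|>n^{-a}\}\big|<e^{-n^b}.
\end{equation}

\smallskip
\noindent(Q2) The Yomdin--Gromov lemma, in the form of \cite{BN}. The \emph{complexity} of a semialgebraic set is the sum of the degrees of its defining polynomials. Let $X\subset[-1,2]^{d+1}$ be semialgebraic, of dimension at most $k$ and complexity at most $D$, with $D\ge2$. For every $\nu$, the set $X$ is covered by the images of $D^{C(d,\nu)}$ maps $(0,1)^k\to X$ of $C^\nu$ norm at most $C(d)$.

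\smallskip
\noindent(Q3) Cartan's estimate \cite[Lecture 11]{Le}. Let $f$ be holomorphic on $|\zeta|\le6R$, with $f(0)\ne0$ and $|f|\le e^\Lambda|f(0)|$. For $t\ge1$ we have $|f|\ge e^{-Ct\Lambda}|f(0)|$ on $|\zeta|\le R$, outside disks whose radii sum to at most $CRe^{-t}$.

\subsection*{The Avalanche Principle}
We need the principle of \cite{GS,DK1,DK2} for complex and possibly singular matrices. In the range that we use, it has a short proof. Here $s_1\ge s_2$ are the two largest singular values.

\begin{lemma}\label{AP}
Let $g_1,\dots,g_k$ be nonzero complex matrices with $s_2(g_i)\le\kappa s_1(g_i)$ and $\theta_i:=\norm{g_{i+1}g_i}/(\norm{g_{i+1}}\norm{g_i})\ge\epsilon$. If $k\kappa\le c\epsilon^2$, then
$$\log\norm{g_k\cdots g_1}=\sum_{i\le k}\log\norm{g_i}+\sum_{i<k}\log\theta_i+O(k\kappa/\epsilon^2).$$
\end{lemma}

\begin{proof}
Assume $\norm{g_i}=1$. Write $g_i=p_i+e_i$, where $p_i$ has rank one and norm one and $\norm{e_i}\le\kappa$. Then $\alpha_i=\norm{p_{i+1}p_i}=\theta_i+O(\kappa)\ge\epsilon/2$ and $\norm{p_k\cdots p_1}=\prod\alpha_i$. In the expansion of $g_k\cdots g_1$, a term with $s$ factors $e_i$ has norm at most $(4\kappa/\epsilon^2)^s\prod\alpha_i$. The terms with $s\ge1$ therefore sum to $O(k\kappa/\epsilon^2)\prod\alpha_i$.
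\end{proof}

\subsection*{Schr\"odinger operators}
For a segment $I$, let $H_I=H_I(V)$ be the restriction of the operator to the corresponding sites, and let $G_I=H_I^{-1}$. The corner entry of $G_I$ is $1/\det H_I$. We use repeatedly the following consequence of the Neumann series:
\begin{equation}\label{stab}
\begin{gathered}
\text{a complex perturbation of $H_I$ of norm at most $(4|I|\norm{G_I})^{-1}$}\\
\text{changes $\norm{G_I}$ and $|\det H_I|$ by a factor of at most $2$.}
\end{gathered}
\end{equation}
The density of states measure is $\cN_V(J)=\int\norm{\mathbf 1_J(H(x))\delta_0}^2dx$. It depends weakly continuously on $V$. The Thouless formula reads
$$L(V-z)=\int\log|t-z|\,d\cN_V(t),\qquad z\in\C.$$
It implies
\begin{equation}\label{thou}
L(V-E-ih)-L(V-E)\ge\tfrac12\log2\cdot\cN_V((E-h,E+h)).
\end{equation}

\section{Visits of an orbit to a thin semialgebraic set}\label{count}

For almost every $\om$, the authors of \cite{LPT} bound the number of visits below by $N^{\frac{d-1}d+\ep}$. They also construct hyperplanes with $N^{\frac{d-1}{d+1}-\ep}$ visits. We show that the second exponent is the correct one. The first step of the proof is the determinant method of E.~Bombieri and J.~Pila \cite{BP}, in the style of \cite{PW,Ha}.

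\begin{theorem}\label{counting}
For every $\ep>0$ there is $C$ with the following property. Let $N,D\ge2$, and let $S\subset[0,1]^d$ be semialgebraic, of complexity at most $D$ and measure at most $N^{-C}$. Then for every $x\in[0,1]^d$,
$$\#\{0\le j<N:\ x+j\om\in S+\Z^d\}\le D^CN^{\frac{\tau-1}{\tau+1}+\ep}.$$
\end{theorem}

\begin{proof}
We may assume that $N$ is large. Let $Z\subset[0,1]^d$ consist of the boundary of the cube and the zeros in the cube of the nonzero polynomials defining $S$. Then $\dim Z\le d-1$ and $\partial S\subset Z$. Every point of $S$ is therefore within $\eta$ of $Z$, where $\eta$ is as large a negative power of $N$ as we wish.

For $t=(j,k)\in\R\times\R^d$, put
$$\Phi(t)=(s,y)=(j/N,\ x+j\om-k).$$
We must count the $t\in\Z^{d+1}$ with $\Phi(t)\in[0,1]\times S$. Call them \emph{visits}. The affine map $\Phi^{-1}$ has coefficients $O(N)$.

\emph{Step 1: auxiliary polynomials.} Let $\mu=\binom{p+d+1}{d+1}$ be the number of monomials $t^\alpha$ of degree at most $p$, and let $\nu=\lfloor(\mu/2)^{1/d}\rfloor$. Since $\nu$ grows like $p^{1+1/d}$, we can fix $p$ so that $\nu\ep/d\ge3p$. We require $\eta\le N^{-3p}$.

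Parametrize $[0,1]\times Z$ by (Q2), and cut each copy of $(0,1)^d$ into cubes of side at most $N^{-\ep/d}$. This gives $D^CN^\ep$ pieces. Take $\mu$ visits $t_1,\dots,t_\mu$ whose images are within $\eta$ of one piece, with chart $\phi$. The monomials composed with $\Phi^{-1}\circ\phi$ have $C^\nu$ norm $O(N^p)$. Replace them by their Taylor polynomials of degree less than $\nu$, which span a space of dimension at most $\nu^d\le\mu/2$. Then the matrix $(t_i^\alpha)$ becomes the sum of a matrix of rank at most $\mu/2$ with entries $O(N^p)$ and a matrix with entries $O(N^{-2p})$.

Its determinant is thus an integer of size $O(N^{-p\mu/2})$, so it vanishes. By Cramer's rule, all visits associated with the piece are zeros of one nonzero polynomial $Q\in\Z[t]$ of degree at most $p$, with coefficients $O(N^{p\mu})$.

Each zero of $Q$ is a zero with nonvanishing gradient of some partial derivative of $Q$, possibly $Q$ itself. It therefore suffices to count the visits with $Q(t)=0$ and $\nabla Q(t)\neq0$, for one integer polynomial $Q$ with these bounds.

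\emph{Step 2: transversality.} Let $P=Q\circ\Phi^{-1}$. At such a visit,
$$\partial_sP=N(\partial_jQ+\om\cdot\nabla_kQ),$$
and $\nabla Q$ is a nonzero integer vector of polynomial size. By \eqref{DC} there is $C_1$, independent of $\eta$, such that $|\partial_sP|\ge N^{-C_1}$ at $(s,y)=\Phi(t)$. We may also assume that $C_1\ge1$ and that $P$ has $C^2$ norm at most $N^{C_1}$ on $[-1,2]^{d+1}$.

We require $\eta\le N^{-6C_1}$, and choose $y'\in Z$ with $|y-y'|\le\eta$. Then $|P(s,y')|\le CN^{-5C_1}$, and $|\partial_sP(s',y')|\ge\frac12N^{-C_1}$ for $|s'-s|\le N^{-3C_1}$. Hence $P(\cdot,y')$ has a simple zero in this interval. It follows that $\Phi(t)$ is within $N^{-2}$ of
$$X=\{(s,y)\in[-1,2]\times Z:\ P(s,y)=0,\ \partial_sP(s,y)\ne0\}.$$
The projection of $X$ to $Z$ has finite fibers, so $\dim X\le d-1$.

\emph{Step 3: counting.} Let $\rho=N^{-1/(\tau+1)}$. By (Q2), the $N^{-2}$-neighborhood of $X$ is covered by $D^C\rho^{1-d}$ cubes of side $\rho$. Since $N\rho=\rho^{-\tau}$, Lemma~\ref{lattice}(b) shows that each cube contains $O(\rho^{d-\tau})$ points of $\Phi(\Z^{d+1})$. Each polynomial thus accounts for at most $D^C\rho^{1-\tau}=D^CN^{\frac{\tau-1}{\tau+1}}$ visits.
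\end{proof}

\section{The large deviation theorem}\label{ldt}

Let $A$ satisfy $0=L_1(A)>L_2(A)$, and fix $0<\delta<1/100$ with $L_2(A)<-100\delta$. There is a neighborhood $\mathcal U$ of $A$ such that for all $B\in\mathcal U$ and all large $n$, the estimate \eqref{weak} holds and
\begin{equation}\label{upper}
L_1(B)\ge-\delta/8,\qquad\sup_{\T^d}\norm{B^{(n)}}\le e^{\delta n},\qquad\sup_{\T^d}\norm{\wedge_2B^{(n)}}\le e^{-100\delta n}.
\end{equation}
The first inequality follows from (Q1). The other two hold for $A$ at some fixed scale, with smaller constants, by subadditivity and unique ergodicity. They pass to nearby $B$ by continuity, and to large $n$ by submultiplicativity.

All constants in this section are uniform in $B\in\mathcal U$. Define
$$\cB_\ell=\{x\in\T^d:\ \norm{B^{(2\ell)}(x)}<e^{-\delta\ell}\}.$$
By \eqref{weak}, $|\cB_\ell|\le e^{-\ell^b}$ for large $\ell$. For an interval $I=[i,j)$ of integers, write $B_I(x)=B^{(j-i)}(x+i\om)$.

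\begin{lemma}\label{chain}
There is $C_0$ with the following property. Let $\ell$ be large and $2\le k\le e^{\delta\ell}$. Suppose that $x+i\ell\om\notin\cB_\ell$ for $0\le i\le k-2$.
\begin{enumerate}
\item[(a)] If $z\in\C^d$ and $\norm{B'-B}_r+|z-x|\le e^{-C_0\ell}$, then
$$\big|\log\norm{B'^{(k\ell)}(z)}-\log\norm{B^{(k\ell)}(x)}\big|\le1.$$
\item[(b)] If $[0,k\ell)$ is divided into $s$ intervals $I$ with endpoints in $\ell\Z$, then
$$\log\norm{B^{(k\ell)}(x)}\ge\sum_I\log\norm{B_I(x)}-s\ell.$$
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{upper}, the matrices $g_i=B^{(\ell)}(x+i\ell\om)$, $0\le i<k$, have norms at least $e^{-2\delta\ell}$. They satisfy the hypotheses of Lemma~\ref{AP} with $\kappa=e^{-96\delta\ell}$ and $\epsilon=e^{-3\delta\ell}$.

For large $C_0$, the perturbation in (a) changes each $g_i$ by at most $e^{-2\ell}$. The hypotheses persist up to a factor $2$, and each term in Lemma~\ref{AP} changes by $O(e^{-\ell})$. This proves (a). For (b), apply Lemma~\ref{AP} to the whole product and to each $B_I(x)$. Each cut omits one term $\log\theta_i\ge-3\delta\ell$.
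\end{proof}

\begin{theorem}\label{LDT}
If $0<\sigma<\frac2{\tau+1}$, then $|\cB_N|\le e^{-N^\sigma}$ for all $B\in\mathcal U$ and all large $N$.
\end{theorem}

\begin{proof}
Fix $\sigma<\sigma'<\frac2{\tau+1}$. Put
$$\ell=\lceil(\log N)^{2/b}\rceil,\qquad\ell_1=\ell^{\lceil2/b\rceil},\qquad\rho=e^{-C_0\ell}.$$
Let $n$ be the least multiple of $\ell_1$ with $n\ge2N$, and let $u(z)=\log\norm{B^{(n)}(z)}$.

The function $B^{(2\ell)}$ is bounded by $e^{C\ell}$ on the strip. On $[0,1]^d$ it is therefore within $e^{-\ell}$ of a polynomial matrix $P$ of degree $O(\ell)$. Thus $\cB_\ell$ is contained in a set $S=\{\sum P_{ij}^2\le Ce^{-2\delta\ell}\}$ of complexity $O(\ell)$. On $S$ we have $\norm{B^{(2\ell)}}\le Ce^{-\delta\ell}$, so \eqref{weak} gives $|S|\le e^{-\ell^b}\le e^{-(\log N)^2}$.

Fix $x_0\in\T^d$ and divide $[0,n)$ into blocks of length $\ell_1$. Mark a block if it contains some $j$ with $x_0+j\om\in\cB_\ell$. By Theorem~\ref{counting}, the number $K$ of marked blocks satisfies $(K+1)\ell_1=o(N^{1-\sigma'})$. The unmarked blocks form at most $K+1$ maximal intervals $I$. Put $\Sigma=\sum_I\log\norm{B_I(x_0)}$. By Lemma~\ref{chain}(a),
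\begin{equation}\label{up}
u(z)\le\Sigma+C(K+1)\ell_1\qquad\text{for }z\in\C^d,\ |z-x_0|\le\rho.
\end{equation}

Next, $n|\cB_{\ell_1}|+e^{-n^b}\le ne^{-\ell^2}+e^{-n^b}=o(\rho^d)$. So there is a real point $x_1$ with $|x_1-x_0|\le\rho/20$ such that $x_1+j\om\notin\cB_{\ell_1}$ for all $0\le j<n$, and
$$u(x_1)\ge nL_1(B)-n^{1-a}\ge-\delta N/3.$$
Apply Lemma~\ref{chain}(b) at $x_1$ and scale $\ell_1$, to the partition formed by the intervals $I$ and the marked blocks. At $x_1$, each marked block has norm at least $e^{-2\delta\ell_1}$. By Lemma~\ref{chain}(a), each $\log\norm{B_I(x_1)}$ is within $1$ of its value at $x_0$. Hence $u(x_1)\ge\Sigma-C(K+1)\ell_1$.

Together with \eqref{up}, this gives $u\le u(x_1)+N^{1-\sigma'}$ on the complex ball $|z-x_0|\le\rho$. On the other hand, for $x\in\cB_N$,
$$u(x)\le-\delta N+C\ell_1\le u(x_1)-\delta N/2.$$

Choose unit vectors $v,w$ such that $f(z)=\langle B^{(n)}(z)v,w\rangle$ satisfies $\log|f(x_1)|=u(x_1)$. Apply (Q3) to $f$ on the complexification of each real line through $x_1$, with $R=\rho/10$, $\Lambda=N^{1-\sigma'}$ and $t=cN^{\sigma'}$. Integration in polar coordinates gives
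$$|\cB_N\cap\{|x-x_0|\le\rho/20\}|\le C\rho^de^{-cN^{\sigma'}}.$$
The torus is covered by $O(\rho^{-d})$ such balls, and the theorem follows.
\end{proof}

\section{The inductive step theorem and other technicalities}\label{ind}

In this section $v\in C^\om_r(\T^d,\R)$ satisfies $v(0)=0$ and $v(x)\ge c|x|^2$. The coupling $\la$ is large, and
$$\cV=\{V\in C^\om_r(\T^d,\R):\ \norm{V-\la v}_r<10\}.$$
Constants do not depend on $\la$ unless stated. As in \cite[Proposition 1.1]{DK3},
\begin{equation}\label{pos}
L(V-E)\ge\log\la-C\qquad\text{for all }V\in\cV,\ E\in\R.
\end{equation}
Indeed, the Schr\"odinger cocycle divided by $\la$ is within $O(1/\la)$ of $\operatorname{diag}(v-s,0)$, where $s=E/\la$. The top exponent of this cocycle is $\int\log|v-s|>-\infty$. For $|s|\le\norm{v}_r+2$, use (Q1) and compactness. For the other $s$, use the Thouless formula.

\subsection*{Two preliminary estimates}
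The first converts a polynomial bound on $G_I$ into exponential decay of its corner entry.

\begin{lemma}\label{det}
There is $c_0>0$ such that if $V\in\cV$, $p\ge1$, and $I$ is a segment of length $n\ge2$ with $\norm{G_I}\le n^p$, then
$$\frac1n\log|\det H_I|\ge L(V)-Cp\big(L(V-in^{-c_0})-L(V)+\la n^{-c_0}\big).$$
\end{lemma}

\begin{proof}
For $0<\eta\le1$, let $D_n(x,\eta)=\log|\det(H_I-i\eta)|$, where $I$ starts at $x$. The function $\log|t-i\eta|$ has Lipschitz constant at most $1/\eta$. Its size and total variation on $[-C\la,C\la]$ are $O(\la/\eta)$. Removing a bond is a perturbation of rank two, so it changes $D_n$ by $O(\la/\eta)$. Cutting $I$ into blocks of length $k$ and averaging over the position of the cuts, we get
$$D_n(x,\eta)=\sum_{j=0}^{n-1}\tfrac1kD_k(x+j\om,\eta)+O\big((n/k+k)\la/\eta\big).$$
Letting $n\to\infty$ shows that $D_k/k$ has mean $L(V-i\eta)+O(\la/(k\eta))$. Its Lipschitz constant in $x$ is $O(\la/\eta)$. With $k=\lfloor\sqrt n\rfloor$, \eqref{birk} now gives, for some small $c_0>0$,
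\begin{equation}\label{Dn}
\tfrac1nD_n(x,\eta)=L(V-i\eta)+O(\la\eta^{-1}n^{-3c_0}).
\end{equation}

Write $D(\eta)=D_n(x,\eta)=\frac12\sum\log(E_j^2+\eta^2)$, where the $E_j$ are the eigenvalues of $H_I$. This function is increasing and convex in $\log\eta$, so
$$D(n^{-p-1})\ge D(n^{-2c_0})-\tfrac{p+1}{c_0}\big(D(n^{-c_0})-D(n^{-2c_0})\big).$$
Since $|E_j|\ge n^{-p}$, we have $D(0)\ge D(n^{-p-1})-1$. Conclude by \eqref{Dn} and the inequality $L(V-i\eta)\ge L(V)$.
\end{proof}

The second estimate uses $d\ge2$ in an essential way. Let $s(x)=\sum_{a=1}^d\sin^2\pi x_a$.

\begin{lemma}\label{vanish}
For every segment $\Omega$ of length $\ell$ there is a trigonometric polynomial $w_\Omega$ that vanishes on $\Omega$ and satisfies
$$\norm{w_\Omega}_r\le1,\qquad w_\Omega(x)\ge e^{-o(\ell)}\dist(x,\Omega)^2\quad\text{on }\T^d.$$
\end{lemma}

\begin{proof}
Fix a large integer $D$, and let $Y\subset\T^d$ be $1/D$-separated in the maximum norm. Put
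$$\chi(x)=\prod_{a=1}^d\Big(\frac{\sin\pi kx_a}{k\sin\pi x_a}\Big)^2,\qquad k=C_1D.$$
Each factor is at most $\min\{1,(2k|x_a|)^{-2}\}$. For a large integer $C_1$ we therefore have $\sum_{y'\ne y}\chi(y-y')\le\frac12$ for all $y\in Y$. Inverting the matrix $(\chi(y-y'))$ gives real trigonometric polynomials $e_y$ with $e_y(y')=\delta_{yy'}$ and $\norm{e_y}_r\le e^{CD}$. The function
$$\Big(1-\sum_{y\in Y}e_y\Big)^2+\sum_{y\in Y}e_y^2\,s(\cdot-y)$$
vanishes on $Y$. By the Cauchy--Schwarz inequality it is at least $cD^{-d}\dist(\cdot,Y)^2$. Dividing by its norm, we obtain $w_Y\ge e^{-CD}\dist(\cdot,Y)^2$ with $\norm{w_Y}_r=1$.

For large $\ell$, a cube of side $2/D$ contains $O(\ell D^{-d})$ points of $\Omega$. A greedy coloring splits $\Omega$ into $q\le C\ell D^{-d}$ separated sets $Y$. Let $w_\Omega=\prod w_Y$.

Let $r_1\le r_2\le\cdots$ be the distances from $x$ to the points of $\Omega$. Among any $i+1$ points of $\Omega$, two have indices differing by at most $\ell/i$. Hence $r_{i+1}\ge c(i/\ell)^\tau$, and
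$$w_\Omega(x)\ge e^{-CDq}\prod_{i\le q}r_i^2\ge e^{-CDq}(cq/\ell)^{Cq}r_1^2\ge e^{-C\ell D^{1-d}}r_1^2.$$
Since $D$ is arbitrary and $d\ge2$, the lemma follows.
\end{proof}

\subsection*{Wells}
Fix integers $K,M\ge1$. From now on, constants may depend on them. Let $\cP$ be the space of real polynomials of degree at most $M$ on $\R^d$, with a fixed norm, and give $\cP^K$ the maximum norm. Write $Jf(x)\in\cP$ for the Taylor polynomial of $z\mapsto f(x+z)$.

We say that the scale $\ell$ is \emph{large} in either of the following situations.
\begin{enumerate}
\item[(I)] $K=M=1$, $\la\ge\la_0$, $\norm{V-\la v}_r\le5$ and $\ell\ge(\log\la)^3$.
\item[(II)] $\la\ge\la_0$ is fixed, $V$ is sufficiently close to a given $V_*\in\cV$, and $\ell\ge\ell_0(V_*,K,M)$.
\end{enumerate}

The \emph{window} of $x$ is the segment $\{x+j\om:|j|\le\ell\}$. Its \emph{half-windows} are $\Omega^\pm=\{x\pm j\om:1\le j\le\ell\}$. Numbering their points by $j$, define
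\begin{equation}\label{F}
F_\ell(V,x)=V(x)-G_{\Omega^+}(1,1)-G_{\Omega^-}(1,1).
\end{equation}
This is the Schur complement of the central site in the window. We call $x$ \emph{$\ell$-regular} for $V$ if
$$\norm{G_{\Omega^\pm}}\le e^{\sqrt\ell}\qquad\text{and}\qquad|\det H_{\Omega^\pm}|\ge e^\ell.$$
We call it \emph{strictly $\ell$-regular} if both bounds hold with a factor $2$ to spare.

If $\ell$ is large and $x$ is $\ell$-regular, then by \eqref{stab} these bounds persist, up to a factor $2$, under complex perturbations of $(V,x)$ of size $e^{-2\sqrt\ell}$. By Cauchy's estimates, under perturbations of half that size,
\begin{equation}\label{der}
\text{the derivatives of $F_\ell$ in $(V,x)$ of any fixed order are at most $e^{O(\sqrt\ell)}$.}
\end{equation}

For $x_1,\dots,x_K\in\T^d$, let $\sep$ be the infimum of $(1+|j|)^\tau|x_i-x_k+j\om|$ over all $i,k,j$ with $i\ne k$ or $j\ne0$. We say that $V$ has \emph{wells of order $M$ and types $P_1,\dots,P_K\in\cP$} at these points if $\sep>0$ and there is $\theta>0$ with the following property. For infinitely many $\ell$, all the $x_i$ are strictly $\ell$-regular and
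$$|JF_\ell(V,x_i)-P_i|\le e^{-\theta\ell}\qquad(1\le i\le K).$$
A well of order $1$ and type $0$ is called \emph{critical}. Our goal is to pass from a critical well to a well of type $0$ and arbitrarily high order.

\begin{lemma}\label{correct}
Suppose that the points of the windows of $x_1,\dots,x_K$ have mutual distances at least $\rho$. There is a linear map $u\mapsto\varphi_u$ from $\cP^K$ to real trigonometric polynomials such that $J\varphi_u(x_i)=u_i$, $J\varphi_u=0$ on all the half-windows, and
$$\norm{\varphi_u}_r\le e^{o(\ell)}\rho^{-C}|u|.$$
In particular, adding $\varphi_u$ to $V$ leaves the half-window matrices unchanged and adds $u_i$ to $JF_\ell(V,x_i)$.
\end{lemma}

\begin{proof}
Let $f_i$ be the product of the $w_\Omega^M$ over all half-windows $\Omega$ and of the $s(\cdot-x_k)^M$ over $k\ne i$. It vanishes to order at least $2M\ge M+1$ at every window point except $x_i$. Moreover $f_i(x_i)\ge e^{-o(\ell)}\rho^C$ and $\norm{f_i}_r\le C$. The functions $\sin2\pi(x-x_i)_a$ are local coordinates at $x_i$. Multiply $f_i$ by the polynomial of degree at most $M$ in these coordinates for which the product has jet $u_i$, and sum over $i$.
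\end{proof}

\subsection*{The inductive step}
We now extend the half-windows to much longer segments, while keeping control of the jets.

\begin{theorem}\label{step}
There are $p,\ep>0$, depending on $K$ and $M$ but not on $\la$, with the following property. Let $\ell$ be large, $N=\lfloor e^{\ep\ell}\rfloor$, and let $x_1,\dots,x_K$ be $\ell$-regular for $V$, with disjoint windows. Consider the \emph{arms}
$$I_i^\pm=\{x_i\pm j\om:1\le j\le n_i^\pm\},\qquad N^{1/4}\le n_i^\pm\le N.$$
Assume that:
\begin{enumerate}
\item[(i)] each window point is at distance at least $N^{-2\tau}$ from every other point of the windows and arms;
\item[(ii)] each arm meets the windows only in its first $\ell$ points and possibly in its last $\ell$ points, which then form a half-window.
\end{enumerate}
Let $F^i(V,z)$ be defined as $F_\ell(V,x_i+z)$ in \eqref{F}, with $I_i^\pm+z$ in place of the half-windows. Then there are potentials $V_u$, depending continuously on $u\in\cP^K$ with $|u|\le e^{-\ell/2}$, such that $\norm{V_u-V}_r\le2/N$ and
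\begin{gather}
\norm{G_I(V_u)}\le N^p,\qquad|\det H_I(V_u)|\ge e^{2|I|}\qquad\text{for every arm }I,\label{arms}\\
|JF^i(V_u,0)-JF_\ell(V,x_i)-u_i|\le e^{-\ell}\qquad(1\le i\le K).\label{jets}
\end{gather}
\end{theorem}

\begin{proof}
Whatever $\ep$ we choose, for large $\ell$ the quantities $e^{o(\ell)}$, $e^{O(\sqrt\ell)}$ and any fixed power of $\la$ are smaller than $N$. Let $W$ be the product of the $w_\Omega^M$ over the $K$ windows. Then $\norm W_r\le1$ and $JW=0$ on the windows. At all other points of the arms, $W\ge N^{-C_1}$, where $C_1=KM(4\tau+1)$.

We first make a Wegner-type choice of $t\in[0,1/N]$. For the potential $V+tW$ and an arm $I$, form the Schur complement of $H_I$ onto the sites outside the half-windows. It is a symmetric matrix independent of $t$, plus $t$ times a diagonal matrix with entries at least $N^{-C_1}$. Each of its eigenvalues therefore has modulus at most $N^{-C_1-3}$ only on a set of $t$ of length at most $2N^{-3}$. There are at most $2KN$ eigenvalues in all, so some $t$ avoids all these sets.

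For this $t$, block inversion and regularity give $\norm{G_I}\le N^{C_1+4}\le|I|^{4C_1+16}$. We claim that Lemma~\ref{det} gives $|\det H_I|\ge e^{3|I|}$. In situation (I), this follows from \eqref{pos} and $L(V-i)\le\log\la+C$, once $\la_0$ is large. In situation (II), $L(V_*-i\eta)$ decreases to $L(V_*)$ as $\eta\downarrow0$, and for fixed $\eta$ both quantities are continuous in the potential. So the error term in Lemma~\ref{det} is at most $1$ near $V_*$ when $\ell$ is large.

Put $p=C_1+5$ and $V_u=V+tW+\varphi_u$. By Lemma~\ref{correct},
$$\norm{\varphi_u}_r\le N^Ce^{-\ell/2}\le N^{-p-2}$$
if $\ep$ is small. Now \eqref{stab} gives \eqref{arms}. It also shows that $\norm{G_I}$ and $|\det H_I|$ change by a factor of at most $2$ when $I$ is translated by a complex $z$ with $|z|\le N^{-p-2}$.

Let $\Omega$ be the initial half-window of $I$. For such $z$, the resolvent identity gives
$$|G_I(1,1)-G_\Omega(1,1)|=|G_\Omega(1,\ell)^2\,G_I(\ell+1,\ell+1)|\le8N^pe^{-2\ell}.$$
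By Cauchy's estimates, $JF^i(V_u,0)$ differs from $JF_\ell(V_u,x_i)$ by at most $N^Ce^{-2\ell}$, which is at most $e^{-\ell}$ for small $\ep$. Finally, $JF_\ell(V_u,x_i)=JF_\ell(V,x_i)+u_i$.
\end{proof}

By \eqref{jets} and Brouwer's fixed point theorem, for any continuous $R=(R_i)$ with $|R(u)|\le e^{-\ell}$ there is $u$ such that
\begin{equation}\label{brouwer}
JF^i(V_u,0)=JF_\ell(V,x_i)+R_i(u)\qquad(1\le i\le K).
\end{equation}

\begin{corollary}\label{realize}
Let $\ell$ be large, and let $x_1,\dots,x_K$ be $\ell$-regular for $V$, with $\sep\ge1/N$. Then some $V'$ with $\norm{V'-V}_r\le4/N$ has wells of types $P_i=JF_\ell(V,x_i)$ at these points.
\end{corollary}

\begin{proof}
Conditions (i) and (ii) hold with all $n_i^\pm=N$. Solving \eqref{brouwer} with $R=0$ gives a potential $V_1$ for which the $x_i$ are $N$-regular and $JF_N(V_1,x_i)=P_i$. Repeat this at the scales $\ell_1=N$, $\ell_{k+1}=\lfloor e^{\ep\ell_k}\rfloor$. The total change of the potential is at most $4/N$, so the estimates of Theorem~\ref{step} apply at every stage.

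The resulting potentials $V_k$ converge to some $V'$, with $\norm{V'-V_k}_r\le4/\ell_{k+1}$. By \eqref{arms}, \eqref{stab} and \eqref{der}, the $x_i$ are strictly $\ell_k$-regular for $V'$, and $|JF_{\ell_k}(V',x_i)-P_i|\le e^{-\ep\ell_k/2}$.
\end{proof}

\subsection*{Creating, splitting and merging wells}

\begin{lemma}\label{start}
For large $\la$, some $V\in\cV$ has a critical well.
\end{lemma}

\begin{proof}
Let $\ell=\lfloor\la^{1/(8\tau)}\rfloor$ and $\rho=\frac\gamma2\la^{-1/8}$. If $|x|\le\rho$ and $0<|j|\le\ell$, then $|x+j\om|\ge\rho$, so $\la v(x+j\om)\ge c\la^{3/4}$. For $|E|\le1$, every such $x$ is therefore $\ell$-regular for $\la v-E$, and
$$F_\ell(\la v-E,x)=\la v(x)-E+O(\la^{-3/4}).$$
The minimum of this function over $|x|\le\rho$ is attained in the interior. It is continuous in $E$, positive for $E=-1$ and negative for $E=1$. So for some $E$ and $x$, both $F_\ell$ and its gradient vanish. Apply Corollary~\ref{realize} in situation (I).
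\end{proof}

From now on $\la$ is fixed, and we work in situation (II).

\begin{lemma}\label{split}
Suppose that $V\in\cV$ has a critical well, and let $M\ge2$. Arbitrarily near $V$ there is a potential with wells of order $M$ whose types $P_1,\dots,P_K$ vanish at $0$ and whose gradients $g_i=\nabla P_i(0)$ have the following property. The set $\{2,\dots,K\}$ is a disjoint union $S_1\cup\dots\cup S_M$, and every homogeneous polynomial of degree $k\le M$ is a linear combination of the $(g_i\cdot z)^k$, $i\in S_k$, with nonnegative coefficients when $k$ is odd.
\end{lemma}

\begin{proof}
Consider one of the finitely many forms $Q(y)=y_1^2\pm y_2^2\pm\dots\pm y_d^2$. The gradients of $Q$ on $\{Q=1\}$ generate an open cone. Hence the $k$th powers of the corresponding linear forms span the homogeneous polynomials of degree $k$. For each $k\le M$, choose points of $\{Q=1\}$ that give a basis, together with their antipodes. Add one further point, for the index $1$.

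The number $K$ of points depends only on $d$ and $M$, and their gradients have the required property. This property is stable under small perturbations of the gradients. It is also preserved by a linear change of variables and by multiplying all the gradients by a common nonzero number.

Let $x_0$ be the critical well, with exponent $\theta$, and let $\ell$ be one of its scales. Put $\kappa=e^{-\theta'\ell}$, where $0<\theta'<\min\{\theta,\ep(K,M)/5\}$. By the pigeonhole principle, we can add $t\,\mathrm{Id}$ with $0\le t\le\kappa$ to the Hessian of $F_\ell(V,\cdot)$ at $x_0$ so that the resulting matrix $\mathbf H$ has no eigenvalue in $(-c\kappa,c\kappa)$. Choose a sign, a form $Q$ and a matrix $T$ with
$$\tfrac12(Ty)\cdot\mathbf H\,Ty=\pm\kappa^4Q(y).$$
Then $\norm T\le C\kappa^{3/2}$, and $\norm{T^{-1}}\le\kappa^{-5/2}$ by \eqref{der}.

Lemma~\ref{correct}, for one point and jets of order two, gives $V_1$ with $\norm{V_1-V}_r\le\kappa^{1/2}$ such that $F_\ell(V_1,\cdot)$ has $2$-jet $\frac12z\cdot\mathbf Hz\mp\kappa^4$ at $x_0$. By \eqref{der},
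$$F_\ell(V_1,x_0+Ty)=\pm\kappa^4\big(Q(y)-1+O(\kappa^{1/3})\big)$$
in the $C^1$ norm on bounded sets of $y$.

Near each of the $K$ chosen points, the zero set of this function contains an arc of diameter at least $c$, because $d\ge2$. We take the arcs short enough that any choice of one gradient from each has the required property. In the variable $x$, the arcs have diameter at least $\kappa^3$.

Choose $x_1,\dots,x_K$ successively on these arcs, with $x_i$ outside the balls of radius $\kappa^4(1+|j|)^{-2}$ around the points $x_k+j\om$, $k<i$, $j\in\Z$. This is possible because the diameters of the balls sum to $O(\kappa^4)$. Then $\sep\ge\kappa^4\ge1/N$, and the $x_i$ are $\ell$-regular for $V_1$. Apply Corollary~\ref{realize}. Since $\ell$ can be arbitrarily large, the resulting potential is as close to $V$ as we wish.
\end{proof}

\begin{lemma}\label{merge}
Suppose that $V\in\cV$ has wells of order $M$ and types $P_1,\dots,P_K$, where $P_2(0)=0$ and $g=\nabla P_2(0)$. Let $1\le k\le M$ and $\alpha\ne0$, with $\alpha>0$ if $k$ is odd. Arbitrarily near $V$ there is a potential with wells of types $P_1',P_3,\dots,P_K$, where
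$$P_1'=P_1+\alpha(g\cdot z)^k+\text{terms of degree greater than }k.$$
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_K$ be the wells, let $\ell$ be one of their scales, and let $N=\lfloor e^{\ep\ell}\rfloor$. In this proof constants may depend on all the data except $\ell$. By Lemma~\ref{lattice}(a) there is $n\in[N^{1/3},2N^{1/3}]$ with
$$|x_1+n\om-x_2|\le CN^{-1/(3\tau)}.$$
Replace $x_2$ by $x_1+n\om$. All the points are still $\ell$-regular. By \eqref{der}, their jets differ from the $P_i$ by amounts exponentially small in $\ell$. The window points have mutual distances at least $c\ell^{-\tau}$. So by Lemma~\ref{correct}, after an exponentially small change of $V$, we may assume that $JF_\ell(V,x_i)=P_i$ for all $i$.

Apply Theorem~\ref{step} with $n_1^+=n_2^-=n-1$, $n_2^+=N-n$, and all other arms of length $N$. Conditions (i) and (ii) follow from the separation of $x_1,x_3,\dots,x_K$. Let $I=I_1^+$ be the segment between $x_1$ and $x_2$, and put $t_u(z)=1/\det H_{I+z}(V_u)$. Eliminating all sites except those of $x_1$ and $x_2$ gives
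\begin{equation}\label{cf}
F_N(V_u,x_1+z)=F^1(V_u,z)-\frac{t_u(z)^2}{F^2(V_u,z)}.
\end{equation}

By the hypothesis on the sign of $\alpha$, there is a continuous real function $\xi=\xi(u)$ with
$$t_u(0)^2=\alpha(-\xi)^{k+1}.$$
Since $(C\la)^{-n}\le|t_u(0)|\le e^{-2(n-1)}$, we have
\begin{equation}\label{xi}
e^{-Cn}\le|\xi|\le e^{-cn}.
\end{equation}

By \eqref{arms}, \eqref{stab} and Cauchy's estimates, the Taylor coefficients of $t_u(z)^2/t_u(0)^2$ of degree at most $k$ are $O(N^C)$. The part of degree $j$ of $1/(\xi+P_2(z))$ is $(-g\cdot z)^j\xi^{-j-1}+O(|\xi|^{-j})$. The Taylor polynomial of degree $k$ of $t_u(z)^2/(\xi+P_2(z))$ is therefore
$$-\alpha(g\cdot z)^k+R_1(u),\qquad\text{where}\quad|R_1(u)|\le CN^C|\xi|\le e^{-\ell}.$$

Solve \eqref{brouwer} with this $R_1$, with $R_2=\xi$, and with $R_i=0$ for $i\ge3$. By \eqref{cf}, $JF_N(V_u,x_1)$ has the form required of $P_1'$. For $i\ge3$ we have $JF_N(V_u,x_i)=P_i$.

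It remains to check that $x_1$ is $N$-regular; for $i\ge3$ this is \eqref{arms}. The left half-window of $x_1$ at scale $N$ is an arm. The right one is $\Omega=I\cup\{x_2\}\cup I_2^+$, and the Schur complement of the site $x_2$ in $\Omega$ is $F^2(V_u,0)=\xi$. By \eqref{arms}, \eqref{xi} and $n\le2N^{1/3}$,
$$\norm{G_\Omega}\le CN^{2p}/|\xi|\le e^{\sqrt N},\qquad|\det H_\Omega|\ge|\xi|e^{2(N-1)}\ge e^N.$$
Now apply Corollary~\ref{realize} at scale $N$ to $x_1,x_3,\dots,x_K$, and take $\ell$ as large as needed.
\end{proof}

\section{The proofs of the main statements}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{main1}]
Passing to $\wedge_kA$ and multiplying by a constant, we may assume that $k=1$ and $L_1(A)=0$. We use the notations of Section~\ref{ldt}.

We first obtain a rate of convergence. Let $B\in\mathcal U$, let $n$ be a large power of $2$, and let $\ell\in[\sqrt n,2\sqrt n]$ be a power of $2$. Choose $x$ such that $x+i\ell\om\notin\cB_\ell$ for $0\le i<2n/\ell$, and such that $B^{(2n)}(x)$, $B^{(n)}(x)$ and $B^{(n)}(x+n\om)$ are not exceptional in \eqref{weak}. Lemma~\ref{chain}(b) gives $L^{(2n)}(B)\ge L^{(n)}(B)-Cn^{-a}$. Summing over powers of $2$,
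\begin{equation}\label{rate}
0\le L^{(n)}(B)-L_1(B)\le Cn^{-a}.
\end{equation}

Fix $\sigma<\sigma'<\frac2{\tau+1}$, and let $B_1,B_2\in\mathcal U$ with $h=\norm{B_1-B_2}_r$ small. Let $N$ be the largest power of $2$ with $h\le e^{-C_0N}$. Let $n$ be a power of $2$ with
$$e^{N^{\sigma'}/4}\le n/N\le e^{N^{\sigma'}/2}.$$
By Theorem~\ref{LDT} and \eqref{weak}, there is $x$ at which Lemma~\ref{chain}(a) applies to $B_1$ with $\ell=N$ and $k=n/N$, and at which neither $B_1^{(n)}$ nor $B_2^{(n)}$ is exceptional. Hence
$$|L^{(n)}(B_1)-L^{(n)}(B_2)|\le n^{-1}+2n^{-a}.$$
With \eqref{rate} we get
$$|L_1(B_1)-L_1(B_2)|\le Cn^{-a}\le Ce^{-c(\log1/h)^{\sigma'}}\le w_\sigma(h).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Translating the phase and the energy, we may assume that $\min v=v(0)=0$. Adding a small positive multiple of $s(x)$, we may assume that $v(x)\ge c|x|^2$. It then suffices to find $V\in\cV$ with the stated properties at $E_0=0$. Positivity is given by \eqref{pos}.

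Let $\mathcal C\subset\cV$ be the set of potentials with a critical well. It is nonempty by Lemma~\ref{start}.

\emph{Flat wells are dense in $\mathcal C$.} Given a potential in $\mathcal C$ and $M\ge2$, apply Lemma~\ref{split}. For $k=1,\dots,M$ in turn, write the negative of the part of degree $k$ of the current type $P_1$ as $\sum_{i\in S_k}\alpha_i(g_i\cdot z)^k$, with $\alpha_i\ge0$ if $k$ is odd. Merge the wells with $\alpha_i\ne0$ into the first one, one at a time, by Lemma~\ref{merge}. This removes the part of degree $k$. It changes neither the lower degrees nor the types of the remaining wells. After finitely many arbitrarily small perturbations, we obtain a potential $V$ with a well $x_1$ of order $M$ and type $0$. In particular $V\in\mathcal C$.

\emph{A flat well concentrates the density of states.} Let $\theta\le\frac12$ be an exponent for this well, and let $\ell$ be one of its scales. Put $\rho=e^{-\theta\ell/(M+1)}$ and $h=e^{-\theta\ell/2}$. For $|x-x_1|\le\rho$, Taylor's formula and \eqref{der} give
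$$|F_\ell(V,x)|\le e^{-\theta\ell+O(\sqrt\ell)}.$$
Define $\psi\in\ell^2(\Z)$ by $\psi_0=1$, by $\psi_{\pm j}=G_{\Omega^\pm}(j,1)$ for $1\le j\le\ell$, and by zero elsewhere. Then $\norm\psi\le e^{O(\sqrt\ell)}$. The vector $H(x)\psi$ is supported at $0$ and $\pm(\ell+1)$, and
$$\norm{H(x)\psi}\le|F_\ell(V,x)|+2e^{-\ell}\le h/2.$$
If $\Pi=\mathbf 1_{(-h,h)}(H(x))$, then $\norm{(1-\Pi)\psi}\le\frac12$. Since $\langle\delta_0,\psi\rangle=1$, it follows that $\norm{\Pi\delta_0}\norm\psi\ge\frac12$. Integrating in $x$, we get for large $\ell$
\begin{equation}\label{conc}
\cN_V((-h,h))\ge c\rho^de^{-O(\sqrt\ell)}>h^{2d/M}.
\end{equation}

\emph{Conclusion.} The set
$$O_k=\{V\in\cV:\ \cN_V((-h,h))>h^{1/k}\text{ for some }0<h<1/k\}$$
is open, because the measure of an open interval is lower semicontinuous in $V$. By \eqref{conc} with $M\ge2dk$, it is dense in the closure of $\mathcal C$ in $\cV$. By Baire's theorem, some $V$ belongs to every $O_k$. Its integrated density of states is not H\"older continuous at $0$.

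Suppose that $|L(V-E)-L(V)|\le C|E|^\alpha$ near $0$, for some $0<\alpha<1$. By the Thouless formula, $L(V-ih)$ is the Poisson integral of the function $L(V-E)$, which has logarithmic growth. Hence $L(V-ih)-L(V)\le Ch^\alpha$ for small $h$. By \eqref{thou}, this contradicts $V\in\bigcap O_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main3}]
For an invertible $d\times d$ matrix $T$ with $\norm T<\frac12$, let $\mathcal E_T=\{Ty:|y|=1\}$. This ellipsoid embeds in $\T^d$. Fix $0<\beta<\frac{d-2}{\tau+1}$, and consider the condition
\begin{equation}\label{many}
\#\{0\le j<n:\ \dist(j\om,\mathcal E_T)<e^{-n}\}\ge n^\beta.
\end{equation}
For each $n_0$, the set of $T$ satisfying \eqref{many} for some $n\ge n_0$ is open. We claim that it is dense.

Fix $T_0$ and a small $\eta>0$, and let $R$ be large. On the integer points $t\in[R,2R]^d$, the function $|t|^2$ takes $O(R^2)$ values. So some value $q$ is taken at least $cR^{d-2}$ times. By Lemma~\ref{lattice}(a), there are vectors $u_i=j_i\om-k_i$ with $k_i\in\Z^d$ such that
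$$0\le j_i\le C_\eta R^\tau,\qquad|\sqrt q\,u_i-T_0e_i|\le\eta\qquad(1\le i\le d).$$
Let $T$ have columns $\sqrt q\,u_i$. For $|t|^2=q$, the points $\sum t_iu_i$ are distinct and lie on $\mathcal E_T$. Each is congruent to $j\om$, where $0\le j=\sum t_ij_i\le C_\eta R^{\tau+1}$. This proves the claim.

By Baire's theorem there is $T$ such that, for every such $\beta$, \eqref{many} holds for infinitely many $n$. For almost every $\om$, the same argument covers all $\beta<\frac{d-2}{d+1}$ at once.

Let $Q(z)=\sum_a(T^{-1}z)_a^2$, and put
$$f(z)=\mu\prod_{k\in\Z^d}\big(1-e^{1-Q(z+k)}\big)^2.$$
This function is entire, periodic, nonnegative on $\R^d$ and not identically zero, and it vanishes on $\mathcal E_T$. Choose $\mu>0$ so that $\int\log f=1$, and set
$$A=\begin{pmatrix}f&0\\0&1\end{pmatrix},\qquad B=\begin{pmatrix}f&h\\h&1\end{pmatrix},\qquad h=e^{-n},$$
where $n$ is large and satisfies \eqref{many}. Then $L_1(A)=1$ and $L_2(A)=0$.

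Let $f_n(x)=\prod_{j=0}^{n-1}f(x+j\om)$. All entries of $B$ are nonnegative, so the upper left entry of $B^{(n)}$ is at least $f_n+h^2$. For the same reason, the upper left entries of the iterates are supermultiplicative. Hence
$$L_1(B)-L_1(A)\ge\frac1n\int\log\big(1+h^2/f_n\big).$$
Let $\rho=\exp(-C_1n^{1-\beta})$. For $|x|\le\rho$, \eqref{many} gives $f_n(x)\le C^n(C\rho)^{n^\beta}$, which is at most $h^2$ if $C_1$ is large. Therefore
$$L_1(B)-L_1(A)\ge c\rho^d/n.$$
For large $n$ this exceeds $w_\sigma(h)=e^{-n^\sigma}$ whenever $\sigma>1-\beta$. Since $1-\frac{d-2}{\tau+1}=\frac{\tau+3-d}{\tau+1}$, the theorem follows.
\end{proof}

\section{Some consequences of the main statements}

\subsection*{Lyapunov spectrum blocks}
The sum of the exponents between two consecutive gaps is a difference of two of the sums in Theorem~\ref{main1}. It therefore has modulus $w_\sigma$ for every $\sigma<\frac2{\tau+1}$. When the Lyapunov spectrum is simple, this applies to each of $L_1,\dots,L_{m-1}$.

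\subsection*{Complex valued cocycles}
Viewing $\C^m$ as $\R^{2m}$ repeats each exponent twice and turns a gap at $k$ into a gap at $2k$. So Theorem~\ref{main1} also holds for $\Mat(m,\C)$-valued cocycles.

\subsection*{The integrated density of states}
Let $V$ be real analytic, with $L(V-E)>0$ for all $E$ in a compact interval $I$. Apply the previous remark to the energies $E$ and $E+ih$, and use \eqref{thou}. For almost every $\om$ and every $\sigma<\frac2{d+1}$, we get
$$\cN_V((E-h,E+h))\le w_\sigma(h)\qquad\text{for all }E\in I\text{ and all small }h.$$
This improves the exponent $1/d^3$ of \cite{Liu}, and for $d=2$ the exponent $1/3$ of \cite{GS}.

\section{Final remarks}

Theorem~\ref{counting} is sharp for almost every $\om$, by the example in \cite{LPT}. Raising the exponent $\frac2{d+1}$ by our method would therefore require more information about the sets $\cB_\ell$ than their complexity and measure. The extremal sets in that example are hyperplanes, whereas Theorem~\ref{main3} uses ellipsoids. This difference accounts for the gap between $\frac2{d+1}$ and $\frac3{d+1}$.

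For everywhere invertible cocycles, and for all cocycles when $d=2$, we have proved that H\"older continuity fails. We do not know whether some exponent $\sigma<1$ fails as well in these cases.

The restriction $\tau\le d+1$ was used only in order to quote (Q1) in its published form.

\end{document}
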